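\documentclass[a4paper,leqno,oneside,11pt]{amsart}
\usepackage[top=2cm,bottom=2cm,left=3cm,right=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\ad}{ad}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\f}{\mathfrak{f}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\ba}{\boldsymbol{a}}
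\newcommand{\bb}{\boldsymbol{b}}
\newcommand{\bc}{\boldsymbol{c}}
\newcommand{\bm}{\boldsymbol{m}}
\newcommand{\bn}{\boldsymbol{n}}
\newcommand{\bx}{\boldsymbol{x}}
\newcommand{\bo}{\boldsymbol{1}}
\newcommand{\bz}{\boldsymbol{0}}
\newcommand{\cyc}{\mathrm{cyc}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\title[The Anderson--Ihara question for punctured CM elliptic curves]
{On the question of Anderson and Ihara for punctured elliptic curves with complex multiplication}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $E$ be the elliptic curve $y^2=x^3+1$. We prove that, for every prime $p\geq 5$, the Galois action on the pro-$p$ fundamental group of $E-\{O\}$ based at $(2,3)$ cuts out the maximal pro-$p$ extension of $\Q(E[p])$ unramified outside $p$, and that the associated graded Lie algebra is free. The same holds for a curve with $j=1728$ and every $p\geq 7$. No regularity hypothesis on $p$ is needed.
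\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and main result}\label{sec:1}

Anderson and Ihara \cite{AI88} asked whether the pro-$p$ fundamental group of $\PP^1-\{0,1,\infty\}$ cuts out the maximal pro-$p$ extension of $\Q(\mu_p)$ unramified outside $p$. We answer the corresponding question for two punctured elliptic curves with complex multiplication, at regular and irregular primes alike.

\subsection{Galois action on fundamental group and its Lie algebra}\label{sec:1.1}

Let $K$ and $\f=(\lambda_1\lambda_2)$ be one of
\[
K=\Q(\sqrt{-3}),\ (\lambda_1,\lambda_2)=(2,\sqrt{-3});
\qquad
K=\Q(i),\ (\lambda_1,\lambda_2)=(1+i,2+i).
\]
Write $\OO$ for the ring of integers of $K$, and $w$ for the order of $\mu=\OO^\times$. In both cases $\mu\to(\OO/\f)^\times$ is bijective. Hence a pair $(E,t)$, consisting of an elliptic curve with complex multiplication by $\OO$ and a generator $t$ of $E[\f]$, is unique up to a unique isomorphism over $\bar K$ and has a canonical model over $K$. In the first case this model is $y^2=x^3+1$ with $t=(2,3)$.

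Fix a prime $p\geq5$ that is prime to $\f$. It may be split or inert in $K$. Put $F=K(E[p])$, and let $\Omega$ be the maximal pro-$p$ extension of $F$ unramified outside $p$. Let $X=E-\{O\}$, and let $\Pi$ be the maximal pro-$p$ quotient of $\pi_1(X_{\bar K},t)$. We study
\[
\rho\colon G_K\to\Aut(\Pi),
\]
together with the pro-$p$ outer Galois representation $\rho'$ of the twice-punctured curve $E-\{O,t\}$.

\begin{lemma}\label{lem:easy}
We have $G_\Omega\subset\Ker(\rho')\subset\Ker(\rho)$.
\end{lemma}
\begin{proof}
Inertia groups away from $p$ act on $E[p^\infty]$ through $\mu$, which acts faithfully on $E[p]$. So $E$ has good reduction over $F$ outside $p$. The order of $t$ is $6$ or $10$, so $t$ never reduces to $O$. Hence $\rho'|_{G_F}$ is unramified outside $p$. Its image is pro-$p$, because $G_F$ acts unipotently on $H_1(E-\{O,t\},\F_p)$.

Now take a tangential basepoint at $t$. An element of $\Ker(\rho')$ acts as conjugation by an element normalizing the inertia group at $t$. That element lies in this inertia group, so it is trivial in $\Pi$.
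\end{proof}

Let $\{L^m\Pi\}$ be the lower central series, and let $F^mG_K$ be the kernel of the action on $\Pi/L^{m+1}\Pi$. Then
\[
\g=\bigoplus_{m>0}F^mG_K/F^{m+1}G_K
\]
is a graded Lie algebra over $\Z_p$. Over the finite extension $C$ of $\Q_p$ fixed in \S\ref{sec:1.4}, the conjugation action of $\Gal(K(E[p^\infty])/K)$ refines the grading to a bigrading.

\subsection{Kernel of Galois action and structure of Lie algebra}\label{sec:1.2}

Our main result is the following.

\begin{theorem}\label{thm:main}
The fixed fields of $\Ker(\rho)$ and of $\Ker(\rho')$ are both equal to $\Omega$.
\end{theorem}

For $y^2=x^3+1$ we have $K\subset\Q(E[p])$, so we obtain a statement over $\Q$.

\begin{corollary}
Let $E$ be the curve $y^2=x^3+1$ over $\Q$. For every prime $p\geq5$, the kernel of the pro-$p$ outer Galois representation of $E-\{O,(2,3)\}$ cuts out the maximal pro-$p$ extension of $\Q(E[p])$ unramified outside $p$.
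\end{corollary}

The proof has a geometric half and an arithmetic half. The geometric half is an elliptic counterpart of the Deligne--Ihara conjecture.

\begin{theorem}\label{thm:free}
The bigraded Lie algebra $\g\otimes C$ is free. It has exactly one free generator in each bidegree $(m_1,m_2)$ with $\min(m_1,m_2)\geq2$, at most one if $\min(m_1,m_2)=1$, and none otherwise.
\end{theorem}

At an irregular prime, $\Gal(\Omega/F)$ has generators and relations that come from ideal classes, and Theorem \ref{thm:free} does not account for them. The arithmetic half, Theorem \ref{thm:cup}, says that every relation is detected by a cup product of norm-compatible elliptic units. It allows us to embed any mod $p$ representation of $\Gal(\Omega/K)$ in a larger one that lifts to characteristic zero with arbitrary weights. For well separated weights, Theorem \ref{thm:free} shows that these lifts are trivial on $\Ker(\rho)$.

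\begin{remark}\label{rmk:limits}
The point $t$ is essential to our argument. We do not determine the kernel of the \emph{outer} representation of $X$, and we do not prove that its Lie algebra $\g_X$ is free. However, $\g_X\otimes C$ is a quotient of $\g\otimes C$. So for our two fields it needs at most one generator in each bidegree, without the vanishing hypothesis in the main theorem of \cite{Is26}.
\end{remark}

\subsection{Earlier work}\label{sec:1.3}

For $\PP^1-\{0,1,\infty\}$, the Lie algebra is free by the work of Hain--Matsumoto \cite{HM03} and Brown \cite{Br12}. Sharifi \cite{Sh02} showed that this answers the question of Anderson and Ihara for odd regular primes.

Ishii \cite{Is23} took up the question for once-punctured CM elliptic curves. He determined the kernel for split $p$ under three assumptions: $p$ does not divide the class number of the ray class field $K(p)$, only two primes of $K(p^2)$ lie above $p$, and $\g_X\otimes\Q_p$ is free on a prescribed set of generators. In \cite{Is26} he proved the generation part of the last assumption, granting cases of Jannsen's conjecture. He also reported that freeness fails for all imaginary quadratic fields of class number one except possibly the two considered here. We know of no result in the literature that determines the kernel for a fixed hyperbolic curve at all but finitely many primes.

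Several of our ingredients adapt known ideas.
\begin{itemize}
\item The choice of $t$, and the reduction modulo an auxiliary prime in Proposition \ref{prp:symbol}, are modelled on Deligne's treatment of $\mathbb{G}_m-\mu_N$, especially for $N=6$ \cite{De10}. The measures in \S\ref{sec:4.1} are variants of Nakamura's \cite{Na95}. For the depth filtration in the CM case see also \cite{Go08,Ma20}.
\item Proposition \ref{prp:lower} uses the method of Sharifi and Venkatesh \cite{SV24}, which was carried over to imaginary quadratic fields in \cite{LSSW}.
\item Proposition \ref{prp:nonzero} uses the method of Sinnott \cite{Si84} and Gillard \cite{Gi85}.
\item Theorem \ref{thm:cup} is an elliptic analogue of a conjecture of McCallum and Sharifi \cite{MS03}. Its proof is an Euler system argument, in the spirit of the vanishing of Kolyvagin systems of core rank zero \cite{MR04}.
\end{itemize}
The two-variable main conjecture \cite{Ru91,JLK11} is used once, in Proposition \ref{prp:kappa}.

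\subsection{Notational conventions}\label{sec:1.4}

\subsubsection*{Complex multiplication}
An element $m\in\OO$ is \emph{normalized} if $m\equiv1\bmod\f$. Every ideal prime to $\f$ has a unique normalized generator $m$, and $K(E[m])$ is the ray class field modulo $m\f$, with Galois group $(\OO/m)^\times$. The curve $E$ has good reduction outside $\f$. Let $\varpi$ be the normalized generator of $(p)$. Put
\[
T_m=\varprojlim_n\,(E[m\varpi^n],\varpi),\qquad T=T_1\subset T_m,\qquad \OO_p=\OO\otimes\Z_p.
\]
We fix an isomorphism $T\cong\OO_p$ and write $T^\times$ for the set of generators of $T$. We have
\[
\Gamma=\Gal(K(E[p^\infty])/K)=\OO_p^\times=\Delta\times\Gamma_1,\qquad \Delta=\Gal(F/K),\quad\Gamma_1\cong\Z_p^2,
\]
and $p$ does not divide the order of $\Delta$.

\subsubsection*{Coefficients and indices}
Let $C$ be a finite unramified extension of $\Q_p$ containing the roots of unity of orders $p^2-1$ and $30$. Let $\OO_C$ be its ring of integers and $\F$ its residue field. Fix $K\subset C$. For $\gamma\in\OO_p$ and $\bm=(m_1,m_2)$, put $\gamma^{\bm}=\gamma^{m_1}\bar\gamma^{m_2}\in C$ and $|\bm|=m_1+m_2$. The character $\gamma\mapsto\gamma^{\bm}$ of $\Gamma$ defines the twist $C(\bm)$. For $\bo=(1,1)$ it is the cyclotomic character $\cyc$. Inequalities between indices are taken componentwise. We use the same letter for a character and its underlying module.

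\subsubsection*{Cohomology}
Let $\G_m$ be the Galois group over $K$ of the maximal extension of $F$ unramified outside $pm$. Put $\G=\G_1$ and $\N=\Ker(\G\to\Gamma)$. Let $H^i_c(\G_m,-)$ denote cohomology relative to the decomposition groups at the primes dividing $pm$. We use the following standard facts \cite{NSW08,Ne06}.
\begin{itemize}
\item The group $\G_m$ has $p$-cohomological dimension at most two. A representation $M$ over a field has Euler characteristic $-\dim M$, and $H^i_c(\G_m,M)$ is dual to $H^{3-i}(\G_m,M^*(1))$.
\item Let $R$ be a \emph{coefficient ring}, that is, a complete noetherian local $\OO_C$-algebra with finite residue field. The cohomology of a finite free $R$-module is computed by a perfect complex in degrees $0,1,2$, compatibly with base change. If $R$ is a domain, cohomology over its fraction field is defined by means of lattices, and the previous item applies to it.
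\item Allowing ramification at a further prime does not change the cohomology, provided that its Frobenius does not have the eigenvalue $1$ on the inertia invariants of $M(-1)$.
\end{itemize}

\section{Elliptic units and their symbols}\label{sec:2}

In this section we construct a system of elliptic units. We show that traces of its symbols from auxiliary levels are sums of symbols of $p$-power level, and that the system does not vanish modulo $p$.

\subsection{A measure built from elliptic units}\label{sec:2.1}

Fix a character $\xi\colon E[\f]\to\OO_C^\times$ that is nontrivial on both $E[\lambda_1]$ and $E[\lambda_2]$. The characters $c\mapsto\xi(\zeta c)$ for $\zeta\in\mu$ are then distinct, even modulo $p$.

\begin{lemma}\label{lem:g}
There is a unique $g\in K(E)^\times\otimes\OO_C$ with divisor $\sum_{c\in E[\f]}\xi(c)(c)$ that is fixed by the norm $[\varpi]_*$. It has the following properties.
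\begin{enumerate}
\item $[m]_*g=g$ for normalized $m$, and $g(P+c)=g(P)^{\xi(c)}$ for $c\in E[\f]$.
\item On a smooth model of $E$ over any finite extension of a completion of $K$, the divisor of $g$ has no vertical component.
\item If $m$ is normalized and $P\in E[m]-\{O\}$, then $g(P)$ is a unit outside $m$.
\end{enumerate}
\end{lemma}
\begin{proof}
The divisor has degree zero and is supported on torsion of order prime to $p$, so it is principal over $\OO_C$. The operator $[\varpi]_*$ fixes the divisor and raises constants to the power $p^2$. Since $p^2-1\in\OO_C^\times$, there is a unique fixed $g$. Uniqueness gives (1). The operator $[\varpi]_*$ multiplies a vertical multiplicity by $p^2$, which gives (2). Away from $m$, the point $P$ does not meet $E[\f]$, so (3) follows from (2).
\end{proof}

For normalized $m$, define $g_m$ on $E[m]$ by $g_m(P)=g(P)$ for $P\neq O$ and $g_m(O)=m^{-1}$. As $g$ has order one at $O$, the lemma gives
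\begin{equation}\label{eq:dist}
\prod_{m'Q=P}g_{mm'}(Q)=g_m(P)\qquad(P\in E[m],\ m'\text{ normalized}).
\end{equation}
By Kummer theory and Shapiro's lemma, the $g_{m\varpi^n}$ therefore define a class
\[
e_m\in H^1(\G_m,\OO_C[[T_m]](1)).
\]
We put $e=e_1$. The map $m\colon T_m\to T$ sends $e_m$ to $e$. The total mass of $e$ is zero, because $g_1(O)=1$.

A continuous function $\varphi$ from $T_m$ or $T_m^2$ to a coefficient ring has \emph{weight} $\vartheta$ if $\varphi(\sigma\bx)=\vartheta(\sigma)\varphi(\bx)$ for all $\sigma\in\G_m$. In the two cases it gives classes
\[
\int\varphi\,de_m\in H^1(\G_m,\vartheta(1)),\qquad
\int\varphi\,d(e_m\cup e_m)\in H^2(\G_m,\vartheta(2)).
\]
For a character $\vartheta$ of $\Aut_{\OO}(T_m)$, let $e_m(\vartheta)\in H^1(\G_m,\vartheta)$ be the integral of the function of weight $\vartheta\,\cyc^{-1}$ that is supported on the generators of $T_m$ and equals $1$ at a fixed generator.

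\subsection{Lowering the level}\label{sec:2.2}

Let $\V$ be the set of primitive vectors in $\OO^2$ whose two coordinates have normalized sum. We make $\V$ a graph by joining $v$ and $v'$ when $\det(v,v')\in\mu$.

\begin{lemma}\label{lem:graph}
The graph $\V$ is connected and contains a cycle.
\end{lemma}
\begin{proof}
The set $\V$ is identified with the set of points of $\PP^1(K)$ that are congruent to $(1:-1)$ neither modulo $\lambda_1$ nor modulo $\lambda_2$. Hyperbolic space has a tessellation with vertex set $\PP^1(K)$ whose edges are the pairs of unit determinant \cite{Cr84}. Its cells are tetrahedra for $\Q(\sqrt{-3})$ and octahedra for $\Q(i)$.

Adjacent vertices are distinct modulo every prime, so each triangular face has a vertex in $\V$. Hence it suffices to show that $\V$ meets each cell in a connected graph. This is clear for a tetrahedron. In an octahedron, opposite vertices have determinant of norm $2$. So we remove one pair of opposite vertices and at most one further vertex, and the rest is connected.

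Finally, the vectors $(a,1-a)$ for $a\in\OO$ span a triangular or square lattice graph in $\V$.
\end{proof}

\begin{proposition}\label{prp:lower}
Let $\varphi$ be a function of some weight on $T^2$ with $\varphi(0)=0$. Let $m$ be normalized, and let $v,v'\in\V$ satisfy $\det(v,v')\in m\mu$. Put
\[
Z=\{(P,Q)\in T_m^2\mid Pv+Qv'\in T^2\}.
\]
If $v=v_0,v_1,\dots,v_l=v'$ is a path in $\V$ with distinct vertices, then
\[
\int_Z\varphi(Pv+Qv')\,d(e_m\cup e_m)=\sum_{i=1}^l\int_{T^2}\varphi(Pv_{i-1}+Qv_i)\,d(e\cup e)
\]
in the cohomology of $\G_m$. For a cycle $v_0,\dots,v_l=v_0$, the right-hand side vanishes in the cohomology of $\G$.
\end{proposition}
\begin{proof}
We treat a path. The proof for a cycle is the same, with the left-hand side omitted.

\emph{Step 1: an identity on $E^2$.} Spread $E^2$ out to an abelian scheme $A$ over $\OO[1/d]$, with $d$ sufficiently divisible. Let $Y\subset A$ be the complement of the curves $\bc+Ev_i$ for $\bc\in E[\f]^2$. Let $\Theta(v,v')\in H^2(Y,\OO_C(2))$ be the trace of the symbol $\{g(P),g(Q)\}$ along the isogeny $(P,Q)\mapsto Pv+Qv'$. We claim that
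\begin{equation}\label{eq:theta}
\Theta(v,v')=\sum_i\Theta(v_{i-1},v_i).
\end{equation}

The residue of $\Theta(v,v')$ along $cv+Ev'$ is the function $cv+Qv'\mapsto g(Q)^{\xi(c)}$. Every $\bc=(c_1,c_2)\in E[\f]^2$ is uniquely of the form $cv+c'v'$, and then $c+c'=c_1+c_2$. By Lemma \ref{lem:g} (1), the residue along $\bc+Ev'$ is therefore
\[
\bc+Qv'\mapsto g(Q)^{\xi(c_1+c_2)}.
\]
This does not depend on $v$. The residue along $\bc+Ev$ is the inverse of the analogous function. So the difference $D$ of the two sides of \eqref{eq:theta} has no residues.

By purity, $D$ extends to $H^2(A,\OO_C(2))$. The extension is unique, since $H^0(-,\OO_C(1))$ vanishes on the removed curves. Each $\Theta$ is fixed by $[\varpi]_*$, hence so is $D$. But $[\varpi]_*$ is divisible by $p$ on the geometric cohomology of $E^2$ in degrees at most two. By the Leray spectral sequence it is topologically nilpotent on the finitely generated module $H^2(A,\OO_C(2))$. Thus $D=0$.

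\emph{Step 2: specialization.} By passing to a limit, we may assume that the coefficient ring is finite. Then $\varphi$ vanishes near $0$ and factors through $E[\varpi^n]^2$ for all large $n$. Let $\bx\in E[\varpi^n]^2$ lie in its support. Among the removed curves, $\bx$ can lie only on the $Ev_i$, and for large $n$ on at most one of them. By Shapiro's lemma it suffices to prove
\begin{equation}\label{eq:special}
\sum_{Pv+Qv'=\bx}\{g_{m\varpi^n}(P),g_{m\varpi^n}(Q)\}
=\sum_i\{g_{\varpi^n}(P_i),g_{\varpi^n}(Q_i)\}
\end{equation}
in $H^2(\OO_{F(\bx)}[1/pm],\OO_C(2))$. Here $P_iv_{i-1}+Q_iv_i=\bx$, and the sum on the left is a corestriction. Since $H^0(-,\OO_C(1))$ vanishes on finite fields, this group injects into the cohomology of $B=\OO_{F(\bx)}[1/d]$, even after enlarging $d$.

If $\bx$ lies in $Y$, then \eqref{eq:special} is the pullback of \eqref{eq:theta}. Suppose $\bx\in Ev_i$. Let $s$ be the pullback under $\det(v_i,-)$ of a local parameter of $E$ at $O$. Pull \eqref{eq:theta} back to $B((s))$ along a formal arc through $\bx$ transversal to $Ev_i$. Principal units are $p$-divisible and may be ignored, as may elements of $\mu$. We obtain \eqref{eq:special}, except that the value of $g$ at $O$ appears as $as$ on the right and as $as/m$ on the left, where $a$ is the leading coefficient of $g$. The symbols involving $as$ cancel, because the residues do. So we may replace $as$ by $\varpi^{-n}$. As $H^2(B,\OO_C(2))$ injects into $H^2(B((s)),\OO_C(2))$, this proves \eqref{eq:special}.
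\end{proof}

We apply this as follows. Represent a class in $(\OO/m)^\times$ by an element $b\in\f$, and take $v=(-b,m)$ and $v'=(1,0)$. The set $Z$ is then
\begin{equation}\label{eq:Zb}
Z_b=\{(P,Q)\in T_m^2\mid Q\equiv bP\bmod T\}.
\end{equation}

\subsection{Nonvanishing modulo $p$}\label{sec:2.3}

Put $R=\F[[\Gamma_1]]$, let $k$ be its fraction field, and let $\alpha\colon\Gamma\to\Gamma_1\subset R^\times$ be the tautological character. A \emph{generic character} is one of the form $\eta\alpha^{\pm1}$, where $\eta$ is a character of $\Delta$.

\begin{proposition}\label{prp:nonzero}
For every generic character $\vartheta$ and every prime $\p\mid p$ of $K$, the image of $e(\vartheta)$ in $H^1(K_\p,k(\vartheta))$ is nonzero.
\end{proposition}
\begin{proof}
The decomposition group at $\p$ is open in $\Gamma$. So for $0\neq f\in R$, the module $H^0(K_\p,(R/f)(\vartheta))$ has finite length. It is therefore zero, since $R/f$ has no nonzero submodule of finite length. Hence $H^1(K_\p,R(\vartheta))$ is torsion-free, and it suffices to prove nonvanishing over $R$.

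Write $\varpi=\pi\pi'$, where $\pi$ is the normalized generator of $\p$. Thus $\pi'=1$ if $p$ is inert. Let $P'$ generate $E[\pi']$ and let $P_n$ generate $E[\pi^n]$. Suppose that the class vanishes. By \eqref{eq:dist} there is then a character $\eta$ of $\Delta$ such that, for all $n$,
\[
\sum_{\delta\in\Delta}g(\delta P_n+\delta P')\otimes\eta(\delta)=0
\quad\text{in }\ \breve K_\p(P_n)^\times\otimes\F.
\]
Here $\breve K_\p$ is the completed maximal unramified extension of $K_\p$.

The formal group of $E$ at $\p$ is a Lubin--Tate group. If $s$ is its parameter, then $s(P_n)$ is a uniformizer, and the ring of integers of $\breve K_\p(P_n)$ modulo $p$ is $\bar\F_p[s]/(s^{d_n})$ with $d_n\to\infty$. The operator $s\frac{d}{ds}\log$ defines a homomorphism from $\breve K_\p(P_n)^\times$ to this ring. Apply it, use Lemma \ref{lem:g} (2), and let $n\to\infty$. We obtain
\[
\sum_{\delta\in\Delta}\eta(\delta)\,\delta_\p\,r([\delta_\p]s+\delta P')=0\quad\text{in }\bar\F_p((s)).
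\]
Here $\delta_\p$ is the $\p$-component of $\delta$, and $r$ is the quotient of $d\log g$ by an invariant differential on the reduction $\bar E$. The poles of $d\log g$ are the points $c\in E[\f]$, with residues $\xi(c)$.

Group the terms according to $\delta_\p$ modulo $\mu$. This gives a relation $\sum_{j=1}^lr_j([\delta_j]s)=0$. The $r_j$ are rational functions on $\bar E$, the $\delta_j$ are roots of unity, $\delta_1=1$, and $\delta_j\notin\mu$ for $j>1$. The residue belonging to $r_1$ at $c-P'$ is $\sum_{\zeta\in\mu}\eta(\zeta)\xi(\zeta c)$. By independence of characters it is nonzero for some $c$. So $r_1$ has a pole.

The Zariski closure $A\subset\bar E^l$ of the formal subgroup $s\mapsto([\delta_j]s)_j$ is an abelian subvariety. Its projections $\phi_j$ are surjective and satisfy $\sum r_j\circ\phi_j=0$. A polar component of $r_1\circ\phi_1$ must be a polar component of $r_j\circ\phi_j$ for some $j>1$. Then $\phi_1$ and $\phi_j$ factor through the same elliptic quotient of $A$, whence $\delta_j\in\End(\bar E)\otimes\Q$. Since $\delta_j$ commutes with $K$, it lies in $K$, and so in $\mu$. This is a contradiction.
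\end{proof}

\section{Cup products of elliptic units}\label{sec:3}

This section contains the arithmetic half of the proof. We keep the notation $R,k,\alpha$ of \S\ref{sec:2.3}.

\subsection{A consequence of tame deformations}\label{sec:3.1}

Let $M$ be a finite-dimensional $\F$-representation of $\G$ whose constituents are characters of $\Delta$. Suppose given a $G_{K_\p}$-stable subspace $M_\p\subset M$ for each $\p\mid p$. Let $U\subset\G$ be the open subgroup acting trivially on $M$ and on $E[p]$. Put
\[
W=M\otimes k(\alpha),\qquad W_\p=M_\p\otimes k(\alpha),\qquad W^\vee=W^*(1).
\]
A subscript $f$ denotes the classes that come from $W_\p$ locally at each $\p\mid p$. We use it in the same way for twists of $W$, and for $W^\vee$ with the subspaces $W_\p^\perp$.

Every decomposition group has infinite image in $\Gamma_1$. Hence the local $H^0$ and $H^2$ of a generic character vanish over $k$, and so does the local $H^1$ away from $p$. Also, $\G/(U\cap\N)$ has open center, so it has a central element on which $\alpha$ is nontrivial. It follows that
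\begin{equation}\label{eq:sah}
\text{restriction to $U\cap\N$ is injective on $H^1(\G,-)$ for subquotients of $W$ and $W^\vee$.}
\end{equation}

Below, $q$ denotes a normalized prime element not dividing $p$ whose Frobenius lies in $U$. For $\phi\in\Hom(\G_q,\F_p)$, let $A_\phi$ be $\F_p[\varepsilon]/(\varepsilon^2)$ with the action $1+\varepsilon\phi$.

\begin{lemma}\label{lem:tame}
Let $a\in H^1_f(\G,W)$ and $b\in H^1_f(\G,W^\vee)$. Suppose that $a$ lifts to $H^1_f(\G_q,W\otimes A_\phi)$ for all $q$ and $\phi$. Then $a(U\cap\N)$ and $b(U\cap\N)$ are orthogonal.
\end{lemma}
\begin{proof}
The class $b$ defines an extension $0\to k(1)\to B\to W\to0$ in which each $W_\p$ lifts to a $G_{K_\p}$-submodule $B_\p$. Put $W_q=B_q=0$. For $Y=W$ or $B$, consider the mapping fibre of the map of cochain complexes
\[
C^\bullet(\G_q,Y)\to\bigoplus_{v\mid pq}C^\bullet(K_v,Y/Y_v).
\]
For $Y=W$ its first cohomology group is $H^1_f(\G_q,W)$. So the obstruction to lifting $a$ to the fibre for $B$ is a class $\partial a\in H^2_c(\G_q,k(1))$, a group dual to $\Hom(\G_q,\F_p)\otimes k$.

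The same construction applies after tensoring with $A_\phi$. By hypothesis, $\partial a$ therefore lifts to $H^2_c(\G_q,k(1)\otimes A_\phi)$. As $\phi$ dies in $H^1(\G_q,A_\phi^*)$, the class $\partial a$ is orthogonal to $\phi$. This holds for all $\phi$, so $\partial a=0$.

Thus $a$ lifts to a class $\hat a\in H^1(\G_q,B)$ that is trivial at $q$ and trivial in each $H^1(K_\p,B/B_\p)$. Being unramified at $q$, it comes from $\G$. Two lifts over $\G$ with these conditions at $p$ differ by an element of $H^1(\G,k(1))=\OO[1/p]^\times\otimes k$ that is locally trivial at $p$. Such an element is zero, as one sees from its valuations. So $\hat a$ does not depend on $q$.

Represent $\hat a$ by a cocycle. For $\sigma\in U$ we have $(\sigma-\alpha(\sigma))(\sigma-1)=0$ on $B$. If $\sigma$ is a Frobenius element at some $q$, then $\hat a(\sigma)\in(\sigma-1)B$. By Chebotarev's theorem and continuity,
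\[
(\sigma-\alpha(\sigma))\,\hat a(\sigma)=0\qquad\text{for all }\sigma\in U.
\]
Let $h$ be the commutator of $\tau,\tau'\in U\cap\N$. It acts trivially on $B$, and
\[
\hat a(h)=\pm\bigl(\langle a(\tau),b(\tau')\rangle-\langle a(\tau'),b(\tau)\rangle\bigr)\in k(1).
\]
Choose $\sigma\in U$ with $\alpha(\sigma)\neq1$. Comparing $h\sigma$ with $\sigma$ gives $\hat a(h)=0$.

So the form $\langle a_1,b_2\rangle-\langle a_2,b_1\rangle$ vanishes on the span of the pairs $(a(\tau),b(\tau))$. This span is a $\G$-submodule of $W\oplus W^\vee$. The two summands have no common constituent, so the span is the direct sum of its two projections. The lemma follows.
\end{proof}

Elliptic units provide the required lifts. Every $\phi$ factors through $\Aut_\OO(T_q)=\Gamma\times(\OO/q)^\times$. For a generic character $\vartheta$, put $\vartheta_\phi=\vartheta(1+\varepsilon\phi)$. The generators of $T_q=T\times E[q]$ form the complement of $T^\times\times\{O\}$ in $T^\times\times E[q]$, and $q\colon T_q\to T$ sends $e_q$ to $e$. Hence
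\begin{equation}\label{eq:euler}
e_q(\vartheta_\phi)\equiv\bigl((\vartheta\,\cyc^{-1})(q)^{-1}-1\bigr)\,e(\vartheta)\pmod\varepsilon,
\end{equation}
where $q$ is viewed in $\Gamma$. The factor is nonzero, because $q$ has infinite order.

\begin{proposition}\label{prp:generic}
For a generic character $\vartheta$, we have $H^2(\G,k(\vartheta))=0$, and $e(\vartheta)$ is a basis of $H^1(\G,k(\vartheta))$. The same holds for $\G_q$.
\end{proposition}
\begin{proof}
By the involution of $R$ we may assume $\vartheta=\eta\alpha$. Take $M=M_\p=\eta$ and $a=e(\vartheta)$. Then $H^2(\G,W)$ is dual to $H^1_f(\G,W^\vee)$. By Proposition \ref{prp:nonzero} and \eqref{eq:sah}, $a(U\cap\N)$ spans $W$. Lemma \ref{lem:tame} applies by \eqref{eq:euler}, and together with \eqref{eq:sah} it gives $H^1_f(\G,W^\vee)=0$. The remaining assertions follow from the facts in \S\ref{sec:1.4}.
\end{proof}

\subsection{Nondegeneracy of cup products}\label{sec:3.2}

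\begin{theorem}\label{thm:cup}
Let $\chi\colon\Delta\to\F^\times$ be a character and $\psi\colon H^2(\G,\chi)\to\F$ a nonzero linear form. Then there is a character $\eta$ of $\Delta$ such that
\[
\psi\bigl(e(\eta\alpha)\cup e(\chi\eta^{-1}\alpha^{-1})\bigr)\neq0\quad\text{in }R.
\]
\end{theorem}
\begin{proof}
Let $\psi$ be a linear form for which all these elements vanish. We show that $\psi=0$. For a function $\varphi$ on $T^2$ of weight $\chi'=\chi\,\cyc^{-2}$, put $\nu(\varphi)=\psi(\int\varphi\,d(e\cup e))$. Call $(P,Q)\in T^2$ \emph{primitive} if $P$ and $Q$ generate $T$ over $\OO_p$.

\emph{Step 1: $\nu$ vanishes on functions supported on primitive pairs.}
Functions of weight $\chi'$ on $T\times T^\times$ have the form $\chi'(Q)f(P/Q)$. So $\nu$ defines an $\F$-valued measure $\nu_1$ on $\OO_p$. Our assumption says that $\nu_1$ vanishes on $\OO_p^\times$.

Let $\pi$ be a normalized prime dividing $p$. By \eqref{eq:dist}, the class $e$ is invariant under multiplication by $\pi$ away from $0$. Thus $\nu_1(\pi S)=\nu_1(S)$ for compact open sets $S$ not containing $0$. So $\nu_1$ is supported on the zero divisors. If $\varpi=\pi\pi'$ splits, the part of $\nu_1$ on $\pi^j\Z_p^\times\times\{0\}$ is invariant under $\pi'$, which topologically generates an open subgroup of $\Z_p^\times$. An $\F$-valued measure with this invariance is zero. The other axis is treated in the same way. In all cases $\nu_1$ is supported at $0$. Its total mass is zero, as that of $e$ is. Hence $\nu_1=0$.

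By symmetry, and by the invariance of $e$ once more, $\nu$ vanishes near every pair in which $P$ or $Q$ is not a zero divisor. This completes the step for inert $p$. For split $p$, the $\Gamma$-orbits of primitive pairs form $\PP^1(\Z_p)^2$, and $\nu$ is supported at the two points $(0,\infty)$ and $(\infty,0)$. Apply Proposition \ref{prp:lower} to a cycle in $\V$. The two masses are carried to the points $(v_{i-1},v_i)$ and $(v_i,v_{i-1})$. These points are all distinct, so both masses vanish.

\emph{Step 2: duality.}
The form $\psi$ is an element of $H^1_c(\G,\chi^{-1}(1))$. In other words it is an extension
\[
0\to\chi^{-1}(1)\to M\to\F\to0
\]
together with a local complement $M_\p$ to $\chi^{-1}(1)$ for each $\p\mid p$. It is zero exactly when all the $M_\p$ come from one global complement. We use the notation of \S\ref{sec:3.1} for this $M$.

Let $Y$ be a representation of $\G$ over $k$. The obstruction to lifting a class $u\in H^1(\G,Y)$ to $M\otimes Y$, compatibly with the local complements, is $\pm u\cup\psi\in H^2_c(\G,\chi^{-1}Y(1))$. It vanishes if $\psi(u\cup u')=0$ for all $u'\in H^1(\G,\chi Y^*)$.

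Put $u=e(\alpha)$ and $u'=e(\chi\alpha^{-1})$. By Proposition \ref{prp:generic} and our assumption, they lift to classes
\[
a\in H^1_f(\G,W),\qquad b\in H^1_f(\G,M\otimes k(\chi\alpha^{-1}))=H^1_f(\G,W^\vee).
\]
The last identification comes from $\wedge^2M=\chi^{-1}(1)$, and under it each $M_\p$ is its own orthogonal complement.

\emph{Step 3: the class $a$ satisfies the hypothesis of Lemma \ref{lem:tame}.}
Fix $q$ and $\phi$. The extension $M$ splits at $q$, and a choice of splitting extends $\psi$ to $H^2(\G_q,\chi)$. Put $u_\phi=e_q(\alpha_\phi)$ and $u'_\phi=e_q(\chi\alpha_\phi^{-1})$. Then $u_\phi\cup u'_\phi$ is the integral over $T_q^2$ of a function of the form
\[
\sum_{d\in(\OO/q)^\times}c_d\,\varphi_0\cdot(1_{Z_d}-1_{T^2}),\qquad c_d\in\F[\varepsilon].
\]
Here $Z_d$ is as in \eqref{eq:Zb}, and $\varphi_0$ is pulled back under the projection $T_q^2\to T^2$ from a function of weight $\chi'$ supported on $(T^\times)^2$.

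Since $q$ is prime to $p$, Proposition \ref{prp:lower} expresses each integral $\int_{Z_d}\varphi_0$ through functions on $T^2$ supported on primitive pairs. By Step 1, we get $\psi(u_\phi\cup u'_\phi)=0$.

By \eqref{eq:euler} and Proposition \ref{prp:generic}, the class $u'_\phi$ generates its cohomology group over $k[\varepsilon]$. The criterion of Step 2, applied to $\G_q$, now shows that $u_\phi$ lifts to $H^1_f(\G_q,W\otimes A_\phi)$. The lift of $u$ to $H^1_f(\G_q,W)$ is unique, because $H^1_c(\G_q,k(\chi^{-1}\alpha)(1))$ is dual to $H^2(\G_q,k(\chi\alpha^{-1}))=0$. So by \eqref{eq:euler}, the lift of $u_\phi$ reduces to a nonzero multiple of $a$.

\emph{Step 4: conclusion.}
Let $W'\subset W$ and $W''\subset W^\vee$ be the submodules spanned by $a(U\cap\N)$ and $b(U\cap\N)$. By \eqref{eq:sah}, $W'$ surjects onto $k(\alpha)$ and $W''\neq0$. By Lemma \ref{lem:tame} they are orthogonal. Hence $W'$ is a line, and it splits $W$. By \eqref{eq:sah} again, $a$ is the image of $u$ under $k(\alpha)\cong W'\subset W$.

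Suppose $W'\neq W_\p$ for some $\p$. Then $W'\to W/W_\p$ is an isomorphism, so $u$ is locally trivial at $\p$. This contradicts Proposition \ref{prp:nonzero}. Thus, over $k$, all local complements come from a global one, and $\psi=0$.
\end{proof}

\section{Structure of Lie algebra}\label{sec:4}

We now prove Theorem \ref{thm:free}. We first show that the leading terms of Galois elements satisfy no relations. We then use Theorem \ref{thm:cup} to show that there are no further generators.

\subsection{Galois action on metabelian quotient}\label{sec:4.1}

Let $S$ be a nonempty finite set of torsion points of order prime to $p$, and let $b$ be another such point. If $b\in S$, we equip it with a tangent vector defined over $K(b)$. Let $\Pi_S$ be the pro-$p$ fundamental group of $(E-S)_{\bar K}$ based at $b$, and put $\Pi_S'=\Ker(\Pi_S\to T)$.

Points of order prime to $p$ lift canonically along the tower of coverings $[\varpi^n]$. This identifies the abelianization of $\Pi_S'$ with the module $\Z_p[[S\times T]](1)$ generated by the inertia groups at the cusps of the tower.

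Let $\sigma\in G_K$ fix $E[p^\infty]$, $S$ and $b$. It acts on $\Pi_S/[\Pi'_S,\Pi'_S]$ through a cocycle $T\to\Z_p[[S\times T]](1)$. We have $H^i(T,\Z_p[[T]])=0$ for $i=0,1$. Hence $\sigma$ acts as conjugation by a unique element of $\Z_p[[S\times T]](1)$. By functoriality for inclusions and translations, its component at $c\in S$ depends only on $b-c$. We denote this measure on $T$ by $\E_\sigma(b-c)$. A change of tangent vector alters $\E_\sigma(O)$ only by a point mass at $0$. For $\ba\geq\bz$, define a character $\E_{\ba}(c)$ by
\[
\E_{\ba}(c)\colon\sigma\mapsto\int_TP^{\ba}\,d\E_\sigma(c).
\]

\begin{lemma}\label{lem:E}
Let $\ba\neq\bz$. The following identities hold on an open subgroup of $G_{K(E[p^\infty])}$.
\begin{enumerate}
\item For $\lambda\in\OO$ prime to $p$, we have $\E_{\ba}(c)=\lambda^{\ba}\sum_{\lambda c'=c}\E_{\ba}(c')$.
\item For $c\in E[\f]$, the character $\E_{\ba}(c)$ is a multiple of $\E_{\ba}(t)$. In particular $\E_{\ba}(O)=\varrho_{\ba}\E_{\ba}(t)$, where $\varrho_{\ba}=0$ if $a_1\not\equiv a_2\bmod w$, and otherwise
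\[
\varrho_{\ba}=\frac{w}{(\lambda_1^{-\ba}-1)(\lambda_2^{-\ba}-1)}.
\]
\item Let $h\in K(E)^\times\otimes\OO_C$ be fixed by $[\varpi]_*$, with divisor $\sum n_c(c)$ supported on points of order prime to $p$. Let $b\in E[\f]$. The Kummer characters of $h(b+P)$ for $P\in E[\varpi^n]$ form a measure on $T$, whose $\ba$-th moment is $\pm\sum n_c\E_{\ba}(b-c)$.
\end{enumerate}
\end{lemma}
In (3), the value of $h$ at a cusp means its leading coefficient with respect to the tangent vector lifted along $[\varpi^n]$.
\begin{proof}
(1) This is functoriality for $[\lambda]\colon E-\lambda^{-1}(c)\to E-\{c\}$, combined with translations.

(2) By (1), we have $\E_{\ba}(\zeta c)=\zeta^{\ba}\E_{\ba}(c)$ for $\zeta\in\mu$. Multiply each $\lambda_j$ by a unit so that it is congruent to $1$ modulo the other. This does not change $\lambda_j^{\ba}$ when $a_1\equiv a_2\bmod w$. For $c\in E[\lambda_2]$, (1) gives
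\[
(\lambda_1^{-\ba}-1)\,\E_{\ba}(c)=\sum_{c'\in E[\lambda_1]-\{O\}}\E_{\ba}(c+c'),
\]
and likewise with the indices exchanged. The factors on the left are nonzero, and $\mu t$ is the set of generators of $E[\f]$. Both assertions follow.

(3) Take $n$ such that $\varpi^n$ fixes the support of the divisor pointwise, and regard $h$ as a function on the covering $[\varpi^n]$. Let $\gamma$ be a loop with class $P=(P_n)\in T$. We compute the monodromy of the $p$-power roots of $h$ along $\sigma(\gamma)\gamma^{-1}$ in two ways. It is the Kummer character of $h(b+P_n)/h(b)$ evaluated at $\sigma$. It is also the mass of $\varpi^nT$ for the measure $(1-[P])\sum n_c\E_\sigma(b-c)$. So, up to the signs fixed by the conventions for paths, the two measures in question differ by a translation-invariant $\OO_C$-valued measure on $T$. Such a measure is zero.
\end{proof}

We put $\varrho_{\bz}=0$. The next lemma is the reason for our choice of $t$.

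\begin{lemma}\label{lem:rho}
Every $\varrho_{\ba}$ has positive valuation at $\lambda_1$.
\end{lemma}
\begin{proof}
Normalize the valuation by $v(2)=1$. We may assume that $a_1\equiv a_2\bmod w$ and that $n=|\ba|$ is positive. Then $n$ is even.

For $\Q(\sqrt{-3})$ we have $\lambda_2^{\ba}=\pm3^{n/2}$. Since $3^{n/2}+1\leq2^n$, we get $v(\varrho_{\ba})=1+n-v(3^{n/2}\mp1)\geq1$.

For $\Q(i)$ we have $v(\varrho_{\ba})=2+n/2-v(\lambda_2^{\ba}-1)$. If this were not positive, then $\lambda_2^{\ba}\equiv1\bmod2^{2+n/2}$. Traces from $\Z[i]$ are even, so taking norms would give $5^n\equiv1\bmod2^{3+n/2}$. But $v(5^n-1)=2+v(n)\leq2+n/2$.
\end{proof}

\subsection{Leading terms}\label{sec:4.2}

Let $\mathcal{H}$ be the Zariski closure of the image of $\rho$ in the automorphism group of the $C$-unipotent completion of $\Pi$. It is an extension of $\mathbb{G}_m^2$ by a prounipotent group $\mathcal{U}$. Choose a splitting. The Lie algebra of the completion of $\Pi$ is then the completion of a free Lie algebra $L$ on elements $x,y$ of bidegrees $(1,0)$ and $(0,1)$. The Lie algebra of $\mathcal{U}$ is the completion of a bigraded subalgebra $\h\subset\Der L$.

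The torus has no invariants in $\h$, and $\Gamma$ is abelian, so $\N$ is Zariski dense in $\mathcal{U}$. As in \cite[\S\S7--8]{HM03} and \cite[\S3.3]{Is26}, it follows that $\h\cong\g\otimes C$. Every finite-dimensional bigraded $\h$-module is a representation of $\mathcal{H}$. It is thus a representation of $\G$ that is trivial on $\Ker(\rho)$. By density, we get injections
\begin{equation}\label{eq:inj}
(\h^{\mathrm{ab}}_{\bm})^*\hookrightarrow H^1(\G,C(\bm)).
\end{equation}

Put $L'=[L,L]$ and $L''=[L',L']$. We identify $L'/L''$ with $C[x,y]$ as a module over this ring, so that the element $1$ is the class of an inertia generator. The graded Lie algebra of $L'$ for its lower central series is the free Lie algebra $\mathcal{L}$ on the vector space $C[x,y]$. The elements $x,y$ act on $\mathcal{L}$ by commuting derivations.

An element $\sigma\in\N$ acts on the metabelian quotient of $\Pi$ as conjugation by $\E_\sigma(t)$. Hence $\delta\in\h_{\bm}$ acts trivially on $L/L''$ unless $\bm=\ba+\bo$ with $\ba\geq\bz$. In that case it acts as $\kappa_{\bm}(\delta)\ad(x^{a_1}y^{a_2})$ for a character $\kappa_{\bm}$ of $\h$. We regard $\kappa_{\bm}$ as a cohomology class by \eqref{eq:inj}. Its restriction to $\N$ is $\E_{\ba}(t)/(a_1!\,a_2!)$.

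Each $\delta\in\h$ maps $L'$ into $L''$. It therefore induces a derivation of degree one of $\mathcal{L}$, which we call its \emph{leading term}.

\begin{proposition}\label{prp:symbol}
The leading term of $\delta\in\h_{\ba+\bo}$ is $\kappa_{\ba+\bo}(\delta)\,d_{\ba}$, where
\[
d_{\ba}(f)=[x^{a_1}y^{a_2},f]-\varrho_{\ba}\,f\cdot[x^{a_1}y^{a_2},1]\qquad(f\in C[x,y]).
\]
The derivations $d_{\ba}$ for $\ba\geq\bz$ freely generate a free Lie algebra.
\end{proposition}
\begin{proof}
Let $\Pi'$ and $\Pi''$ be the first two derived subgroups of $\Pi$. Choose a path from $t$ to a tangential basepoint at $O$ that respects the canonical lifts along the tower. Let $z\in\Pi$ be the corresponding inertia generator.

For $\sigma\in G_{K(E[p^\infty])}$, the actions at the two basepoints differ by conjugation by an element of $\Pi'$. Its class modulo $\Pi''$ must be $\E_\sigma(t)-\E_\sigma(O)$, and the action at $O$ fixes $z$. Write $\rho(\sigma)$ as conjugation by a lift of $\E_\sigma(t)$, composed with an automorphism $\sigma'$. Then $\sigma'$ is trivial on $\Pi/\Pi''$, and it conjugates $z$ by a lift of $-\E_\sigma(O)$. For $\gamma\in\Pi$ we therefore have $\sigma'(\gamma z\gamma^{-1})\equiv\gamma\sigma'(z)\gamma^{-1}$ modulo $[\Pi',\Pi'']$. So the leading term of $\rho(\sigma)$ is
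\[
f\mapsto[\E_\sigma(t),f]-f\cdot[\E_\sigma(O),1].
\]
The constant term of $\E_\sigma(O)$ does not contribute. The first assertion now follows from Lemma \ref{lem:E} (2) and density.

By Lemma \ref{lem:rho}, the $d_{\ba}$ are defined over the localization of $\OO$ at $\lambda_1$, and $d_{\ba}\equiv\ad(x^{a_1}y^{a_2})$ modulo $\lambda_1$. The monomials are free generators of $\mathcal{L}$, and a free Lie algebra of rank at least two has trivial center over any field. So the $d_{\ba}$ satisfy no Lie relation modulo $\lambda_1$. Hence they satisfy none over $K$, and none over $C$.
\end{proof}

\begin{corollary}\label{cor:cup0}
Put $e^{\ba}=\int_TP^{\ba}\,de\in H^1(\G,C(\ba+\bo))$. Then $e^{\ba}\cup e^{\bb}=0$ for all $\ba,\bb\geq\bz$.
\end{corollary}
\begin{proof}
We have $e^{\bz}=0$. For $\ba\neq\bz$, the class $e^{\ba}$ is a multiple of $\kappa_{\ba+\bo}$, by Lemma \ref{lem:E} (2) and (3). The brackets of pairs of distinct $d_{\ba}$ are linearly independent. So the form $\kappa_{\ba+\bo}\wedge\kappa_{\bb+\bo}$ vanishes on the kernel of the bracket $\wedge^2\h\to\h$, and is a coboundary. Thus there is a three-dimensional triangular bigraded $\h$-module with these two characters next to the diagonal. The corner entry of the corresponding representation of $\G$ trivializes their cup product.
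\end{proof}

\subsection{Generators}\label{sec:4.3}

\begin{proposition}\label{prp:H2}
For $\bm\geq(2,2)$ we have $H^2(\G,C(\bm))=0$ and $\dim H^1(\G,C(\bm))=1$.
\end{proposition}
\begin{proof}
The second assertion follows from the first by the Euler characteristic formula. For $\bm=(2,2)$, the first follows from the finiteness of $K_2(\OO_F[1/p])$ and \cite{Ta76}. So let $\ba=\bm-(2,2)\neq\bz$.

Suppose that there is a surjection $\psi\colon H^2(\G,\OO_C(\bm))\to\OO_C$. Define a measure $\nu$ on $\Gamma$ by
\[
\nu(f)=\psi\Bigl(\int_{(T^\times)^2}f(P/Q)\,Q^{\ba}\,d(e\cup e)\Bigr).
\]
We have $H^2(\G,\OO_C(\bm))/p=H^2(\G,\F(\bm))$. So Theorem \ref{thm:cup} shows that $\nu\neq0$.

Let $\eta$ be a character of $\Gamma$ of conductor exactly $m=\varpi^s$, with $s\geq1$. Identify $T_m$ with $T$ by multiplication by $m$. Then $e_m$ becomes $e$, and $Z_b$ becomes the set $\{Q\equiv bP\bmod m\}$. As $\eta$ is primitive, the function $\sum_b\eta(b)^{-1}1_{Z_b}$ vanishes outside $(T^\times)^2$, and it equals $\eta(P/Q)$ there. Hence
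\[
\nu(\eta)=\sum_{b\in(\OO/m)^\times}\eta(b)^{-1}\,\psi\Bigl(\int_{Z_b}Q^{\ba}\,d(e\cup e)\Bigr).
\]
Apply Proposition \ref{prp:lower} to each integral. The function $\varphi$ that occurs is a polynomial of bidegree $\ba$ in the coordinates and their conjugates, so it vanishes at $0$. Each integral is thus a linear combination of classes $e^{\bb}\cup e^{\ba-\bb}$. These vanish over $C$ by Corollary \ref{cor:cup0}. So $\nu(\eta)=0$.

These characters $\eta$ are Zariski dense in $\Spec\OO_C[[\Gamma]]$. This is clear for inert $p$. For split $p$, on each component they include the pairs of nontrivial $p$-power roots of unity of equal order. These give infinitely many points on each of the infinitely many curves $\{(\zeta,\zeta^a)\}$, $a\in\Z_p^\times$. Hence $\nu=0$, a contradiction.
\end{proof}

\begin{proposition}\label{prp:kappa}
For $\bm\geq(2,2)$, the class $\kappa_{\bm}$ is a basis of $H^1(\G,C(\bm))$.
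\end{proposition}
\begin{proof}
Let $\mathfrak{a}$ be an ideal prime to $6p\f$. Let $\theta_{\mathfrak{a}}$ be the norm-compatible function on $E$ with divisor $\mathrm{N}\mathfrak{a}\cdot(O)-E[\mathfrak{a}]$, as in \cite[\S15]{Ka04}. Put $\Lambda=\OO_C[[\Gamma]]$ and $\mathbf{H}^i=H^i(\OO[1/p\f],\Lambda(1))$. The elliptic units $\theta_{\mathfrak{a}}(t+P)$, for generators $P$ of $E[\varpi^n]$, define a class $\zeta_{\mathfrak{a}}\in\mathbf{H}^1$.

The main conjecture (\cite{Ru91}, \cite[Theorem 5.2]{JLK11}) says that $\mathbf{H}^1$ has rank one, and that $\mathbf{H}^2$ and $\mathbf{H}^1/\sum_{\mathfrak{a}}\Lambda\zeta_{\mathfrak{a}}$ are torsion with the same characteristic ideal. Localize at the point at which $\Lambda(1)$ specializes to $C(\bm)$. Since $|\bm|>2$, the Euler factors at $\f$ become units, and so does $\mathrm{N}\mathfrak{a}-\sigma_{\mathfrak{a}}$ for a suitable $\mathfrak{a}$. The submodule of elliptic units is then generated by this one class $\zeta_{\mathfrak{a}}$.

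By Proposition \ref{prp:H2}, the localization of $\mathbf{H}^2$ is zero, and that of $\mathbf{H}^1$ is free of rank one with fibre $H^1(\G,C(\bm))$. So $\zeta_{\mathfrak{a}}$ is a generator, and its image in the fibre is nonzero.

This image is the $\ba$-th moment over $T^\times$ of the measure in Lemma \ref{lem:E} (3), for $h=\theta_{\mathfrak{a}}$, $b=t$ and $\ba=\bm-\bo$. By norm compatibility it is $\prod_{\pi\mid p}(1-\pi^{\ba})$ times the moment over $T$, where $\pi$ runs over normalized primes. By the three parts of that lemma, the latter moment is a multiple of $\E_{\ba}(t)$. Hence $\kappa_{\bm}\neq0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:free}]
Let $\delta\in\h_{\bm}$ with $m_2\leq1$, and suppose that $\delta$ acts trivially on $L/L''$. Elements of $L''$ have degree at least two in $y$, so $\delta(x)=0$. The leading term of $\delta$ vanishes, so $\delta([x,y])\in[L',L'']$. Elements of $[L',L'']$ have degree at least three in $y$, so $[x,\delta(y)]=\delta([x,y])=0$. As $\delta(y)\in L''$, this forces $\delta=0$. The same holds if $m_1\leq1$.

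Thus $\h_{\bm}=0$ unless $\bm\geq\bo$, and $\kappa_{\bm}$ is injective on $\h_{\bm}$ if $\min(m_1,m_2)=1$. For $\bm\geq(2,2)$, the character $\kappa_{\bm}$ is a basis of $(\h_{\bm}^{\mathrm{ab}})^*$, by \eqref{eq:inj} and Proposition \ref{prp:kappa}.

Whenever $\kappa_{\bm}\neq0$, choose $\sigma_{\bm}\in\h_{\bm}$ with $\kappa_{\bm}(\sigma_{\bm})=1$. These elements generate $\h$. Suppose that they satisfy a nontrivial Lie relation. Its part of smallest bracket length would give a relation among the $d_{\bm-\bo}$, contradicting Proposition \ref{prp:symbol}.
\end{proof}

\section{Determination of the kernel}\label{sec:5}

In this section we prove Theorem \ref{thm:main}. Let $J\subset\G$ be the kernel of $\rho$. We show that $J$ acts trivially on certain families of triangular representations, and that these families contain all mod $p$ representations of $\Gal(\Omega/K)$.

\subsection{Triangular families}\label{sec:5.1}

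Put $\Lambda_r=\OO_C[[\Gamma_1^r]]$, and let $\alpha_1,\dots,\alpha_r\colon\Gamma\to\Lambda_r^\times$ be the tautological characters. A \emph{family} of rank $r$ is a continuous upper triangular representation of $\G$ on $\Lambda_r^r$ with diagonal $(\eta_1\alpha_1,\dots,\eta_r\alpha_r)$, where the $\eta_i$ are characters of $\Delta$.

\begin{lemma}\label{lem:family}
The group $J$ acts trivially on every family.
\end{lemma}
\begin{proof}
First let $V$ be an upper triangular representation over $C$ with diagonal $C(\bn_1),\dots,C(\bn_r)$, where $\bn_i-\bn_j\geq(2,2)$ for $i<j$. We show by induction that $V$ comes from $\mathcal{H}$. We may assume this for the subrepresentation $V'$ of dimension $r-1$. It then suffices to show that
\[
\Ext^1_{\mathcal{H}}(C(\bn_r),V')\to\Ext^1_{\G}(C(\bn_r),V')
\]
is surjective. This holds for each constituent of $V'$ by Proposition \ref{prp:kappa}. The left-hand side is right exact in $V'$, because $\h$ is free. Surjectivity follows by d\'evissage. So $J$ acts trivially on $V$.

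The indices $\bn$ that induce a given character of $\Delta$ form a coset of a subgroup of $\Z^2$ of index prime to $p$. The inequalities above are compatible with any congruence conditions. So the specializations of a family that have the above form correspond to a dense set of $(\bn_i)\in\Z_p^{2r}$. An element of $\Lambda_r$ vanishing at all of them is zero.
\end{proof}

For $I\subset\{1,\dots,r\}$, let $k_I$ be the fraction field of the quotient of $\Lambda_r/p$ in which $\alpha_i=1$ for all $i\in I$. A \emph{fibre} is a representation $W=\tilde W\otimes k_I$, where $\tilde W$ is a family. We call the variables indexed by $I$ \emph{frozen}. When a new variable $\alpha_{r+1}$ is added, frozen or not, we extend scalars without changing the notation.

\begin{lemma}\label{lem:lift}
Let $W$ be a fibre of rank $r$. Add a variable, and let $\vartheta=\eta\alpha_{r+1}$ for a character $\eta$ of $\Delta$. If $H^2(\G,W\otimes\vartheta^{-1})=0$, then every extension of $\vartheta$ by $W$ is isomorphic to a fibre. The hypothesis holds whenever the new variable is not frozen.
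\end{lemma}
\begin{proof}
Consider the perfect complex that computes the cohomology of $\tilde W\otimes\vartheta^{-1}$ over $\Lambda_{r+1}$. Localize it at the prime defining the fibre. By Nakayama's lemma its last differential is surjective. Hence every class in $H^1$ of the fibre has a nonzero multiple that lifts to $\Lambda_{r+1}$. This lift defines the required family.

If the new variable is not frozen, each constituent of $W\otimes\vartheta^{-1}$ is obtained from a generic character along an injective map of $R$. Its $H^2$ vanishes by Proposition \ref{prp:generic}.
\end{proof}

\subsection{Removing obstructions}\label{sec:5.2}

\begin{proposition}\label{prp:kill}
Let $W$ be a fibre and $\eta$ a character of $\Delta$. After extension of scalars, $W$ embeds in a fibre $W^+$ with $H^2(\G,W^+\otimes\eta^{-1})=0$.
\end{proposition}
\begin{proof}
Suppose that $H=H^2(\G,W\otimes\eta^{-1})$ is nonzero. It suffices to enlarge $W$ so that the dimension of this group drops.

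Let $W_1\subset\dots\subset W_r=W$ be the standard flag. Take the least $i$ for which $H^2(\G,W_i\otimes\eta^{-1})\to H$ is nonzero. Since $H^2$ is right exact, this map factors through the $H^2$ of $(W_i/W_{i-1})\otimes\eta^{-1}$. By Proposition \ref{prp:generic}, the $i$-th variable must be frozen. With $\chi=\eta_i\eta^{-1}$, we thus obtain a nonzero $\F$-linear map $\psi\colon H^2(\G,\chi)\to H$.

Add a variable $\alpha=\alpha_{r+1}$ that is not frozen. By Theorem \ref{thm:cup} and the skew-symmetry of the cup product, there is a character $\vartheta=\eta'\alpha$ such that the classes
\[
u=e(\eta_i\vartheta^{-1}),\qquad u'=e(\vartheta\eta^{-1})
\]
satisfy $\psi(u\cup u')\neq0$ in $H\otimes_\F R$. This element remains nonzero over the new field of scalars, because $k_I\otimes_\F R$ embeds in that field.

As in Lemma \ref{lem:lift}, we have $H^2(\G,W_{i-1}\otimes\vartheta^{-1})=0$. So $u$ lifts to $H^1(\G,W_i\otimes\vartheta^{-1})$. The lift defines an extension
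\[
0\to W\to W^+\to\vartheta\to0,
\]
which is a fibre by the same lemma. We have an exact sequence
\[
H^1(\G,\vartheta\eta^{-1})\to H^2(\G,W\otimes\eta^{-1})\to H^2(\G,W^+\otimes\eta^{-1})\to H^2(\G,\vartheta\eta^{-1})=0.
\]
The first map sends $u'$ to $\pm\psi(u\cup u')\neq0$. So the dimension has dropped.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $V$ be a finite-dimensional $\F$-representation of $\Gal(\Omega/K)$. We show by induction on $\dim V$ that, after extension of scalars, $V$ embeds in a fibre.

The group $\Gal(\Omega/F)$ is pro-$p$. So if $V\neq0$, there is an exact sequence $0\to V_0\to V\to\eta\to0$ with $\eta$ a character of $\Delta$. By induction and Proposition \ref{prp:kill}, the representation $V_0$ embeds in a fibre $W$ with $H^2(\G,W\otimes\eta^{-1})=0$. The pushout of $V$ along $V_0\to W$ is an extension of $\eta$ by $W$ that contains $V$. It is a fibre by Lemma \ref{lem:lift}, applied with a frozen variable. This completes the induction.

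By Lemma \ref{lem:family}, the group $J$ acts trivially on every such $V$. Taking for $V$ the regular representations of the finite quotients of $\Gal(\Omega/K)$, we find that $\Ker(\rho)\subset G_\Omega$. Together with Lemma \ref{lem:easy}, this proves the theorem.
\end{proof}

\end{document}
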